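\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\an}{\mathrm{an}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Dual boundary complexes of character varieties]{Handleslides and Dual Boundary Complexes of Character Varieties of Positive Genus}
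\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a generic $\GL_n(\C)$ character variety of complex dimension $d$. Katzarkov, Noll, Pandit and Simpson conjectured that the dual boundary complex of $M$ is homotopy equivalent to $S^{d-1}$. Su proved this when the monodromy at some puncture has distinct eigenvalues. We prove it in every positive genus and every rank, with no such hypothesis. As a corollary, the conjecture holds for the twisted character varieties of closed surfaces. The proof cuts the surface along a curve, sweeps a collection of handleslides along the resulting braid, and controls the symmetric group that permutes the eigenvalues on the cut.
\end{abstract}

\maketitle

\section{Introduction}

Nonabelian Hodge theory gives two algebraic descriptions of the space of representations of a surface group. One is the character variety $M$, which is affine. The other is a moduli space of Higgs bundles, which maps properly onto a vector space of half its dimension. If $M$ has complex dimension $d$, the directions at infinity in that vector space form a sphere $S^{d-1}$. Katzarkov, Noll, Pandit and Simpson \cite{KNPS} conjectured that this sphere can be read from $M$ itself: the dual complex $\D(M)$ of the boundary of a normal crossing compactification should be homotopy equivalent to $S^{d-1}$. This is known as the homotopy type conjecture, or the weak geometric $P=W$ conjecture; see also \cite{Simpson}.

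Several cases have been settled. Komyo \cite{Komyo} and Simpson \cite{Simpson} treated rank two on punctured spheres. Mauri, Mazzon and Stevenson \cite{MMS} treated closed surfaces in genus one or rank one, and \cite{AFF} constructs a compactification with spherical dual complex for the singular $\SL_2$ character variety of a closed surface. In arbitrary rank and genus, the strongest result known to us is due to Su \cite{Su1}. It proves the conjecture for generic character varieties with at least one puncture whose monodromy has distinct eigenvalues. Without such a puncture, Mellit's curious hard Lefschetz theorem \cite{Mellit} shows that $\D(M)$ has the \emph{rational} homology of a sphere; see \cite{MMS,Su1}. To our knowledge the homotopy type has remained open in that case, which includes the twisted character varieties of closed surfaces.

One step of our proof has an analog in Legendrian knot theory. To compare two Morse complex sequences, Henry and Rutherford \cite{HR} carry one collection of handleslides across a front diagram and record how it changes at each crossing or cusp. A collection of handleslides is a unitriangular matrix, and a similar sweep can be run along a sequence of flags, where it produces the coordinates of Deodhar \cite{Deodhar}. It cuts the varieties in question into products of tori and affine spaces, indexed by normal rulings. This was done for augmentation varieties in \cite{HR2} and for character varieties in \cite{Mellit,Su1}.

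The puncture with distinct eigenvalues is needed there to supply a flag from which to start the sweep. We get a flag instead by ordering the eigenvalues of the monodromy along a nonseparating curve. Forgetting the order is a quotient by $S_n$, and a finite quotient of a sphere can have torsion in its homology. Lemma~\ref{l:quotient} shows that none appears here, and this leads to the following.

\begin{theorem}\label{t:main}
Let $M$ be a generic $\GL_n(\C)$ character variety of genus $g\geq 1$ and complex dimension $d$. Then $\D(M)$ is homotopy equivalent to $S^{d-1}$.
\end{theorem}

Corollary~\ref{c:closed} states the result for closed surfaces. We prove nothing new in genus zero or for singular character varieties. We also do not address the full geometric $P=W$ conjecture, which asks for the equivalence to be compatible with the Hitchin map.

Section~\ref{s:background} collects the facts that we need about character varieties, dual complexes, valuations and flags. Theorem~\ref{t:main} and its corollary are proved in Section~\ref{s:results}.

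\section{Background}\label{s:background}

Write $B=TU\subset\GL_n(\C)$ for the upper triangular group, with $T$ diagonal and $U$ unitriangular, and put $N=\dim U$. Let $W=S_n$ be the group of permutation matrices, with length function $\ell$ and longest element $w_0$. Let $T^\circ\subset T$ consist of the elements $a=(a_1,\dots,a_n)$ with distinct entries. Varieties are reduced and quasi-projective, but need not be irreducible.

\subsection{Character Varieties}

Fix $k\geq1$ and semisimple conjugacy classes $\cC_1,\dots,\cC_k\subset\GL_n(\C)$. They are \textbf{generic} if $\prod_j\det\cC_j=1$ and, for $0<r<n$, no choice of $r$ eigenvalues from each class has total product $1$. The \textbf{generic character variety} of genus $g$ is
\[
M=\bigl\{(A_i,D_i,C_j) : C_j\in\cC_j,\ [A_1,D_1]\cdots[A_g,D_g]\,C_1\cdots C_k=1\bigr\}/\PGL_n,
\]
where $[A,D]=ADA^{-1}D^{-1}$. By \cite{HLRV1,HLRV2}, the quotient map is a principal bundle, and $M$ is smooth, affine and connected of dimension $d=2+(2g-2)n^2+\sum_j\dim\cC_j$.

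If $n=1$, or if $g=1$ and all classes are central, then $M$ is a torus \cite{HRV} and Theorem~\ref{t:main} is clear. \emph{From now on we assume that $n\geq2$, and that either $g\geq2$, or $g=1$ and some class is not central.} Put $A=A_1$, $D=D_1$ and $\Pi=[A_2,D_2]\cdots[A_g,D_g]\,C_1\cdots C_k$. The defining relation becomes
\begin{equation}\label{e:relation}
DAD^{-1}=\Pi A.
\end{equation}
If $z$ commutes with $A$, then replacing $D$ by $Dz$ preserves \eqref{e:relation}. We call this operation a \textbf{twist}.

\subsection{Dual Boundary Complexes}

Let $X$ be a smooth connected complex variety, and choose a smooth projective compactification whose boundary is a simple normal crossing divisor. The \textbf{dual boundary complex} $\D(X)$ has an $i$-simplex for each component of each intersection of $i+1$ boundary components. Its homotopy type depends only on $X$; see \cite{Payne,Thuillier}.

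For a variety $X$ over a complete nonarchimedean field $K$, let $X^\an$ be its Berkovich analytification \cite{Berkovich}. This is a locally compact Hausdorff space. The field $\C$ always carries the trivial absolute value, and $H^*_c$ denotes compactly supported sheaf cohomology with coefficients in $\Z$. We use the following standard facts.

\begin{enumerate}
\item[(F1)] The fiber of $X^\an\to X'^{\,\an}$ over a point is the analytification of the algebraic fiber over its completed residue field. If $\Gamma$ is a finite group acting on $X$, then $(X/\Gamma)^\an=X^\an/\Gamma$. If $L/K$ is finite Galois, then $X^\an=X_L^\an/\mathrm{Gal}(L/K)$.
\item[(F2)] The space $(\mathbb P^1_K)^\an$ is a compact tree. It is contractible, as is the subtree spanned by finitely many $K$-points.
\item[(F3)] For a smooth connected complex variety, $H^i_c(X^\an)\cong\widetilde H^{i-1}(\D(X))$. This follows by Mayer--Vietoris from the contractibility of the analytification of a smooth connected projective variety \cite{Thuillier}.
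\item[(F4)] If a finite group acts on a compact Hausdorff space with the integral cohomology of a point, then the orbit space also has the integral cohomology of a point. This is Floyd's theorem; see \cite[Ch.~III, \S7]{Bredon}.
\end{enumerate}

Call a locally compact space \textbf{negligible} if its $H^*_c$ vanishes, and call a variety negligible if its analytification is. Removing a negligible closed or open subset does not change $H_c^*$. A space that maps to a locally compact space with negligible fibers is negligible, by the Leray spectral sequence. By (F2), $\A^1_K$ is negligible. Applying (F4) to one-point compactifications shows that the quotient of a negligible space by a finite group is negligible.

\begin{lemma}\label{l:negligible}
A complex variety $X$ is negligible in each of the following cases.
\begin{enumerate}
\item[(a)] $\Ga$ acts on $X$ without fixed points.
\item[(b)] Some negligible variety is a torsor over $X$ under a torus, or an \'etale locally trivial bundle over $X$ whose fiber is a partial flag variety.
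\item[(c)] $X$ is smooth, and some $U$-torsor over $X$ is isomorphic to $Z\times\A^b$ with $b>N$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Rosenlicht's cross-section theorem \cite{Rosenlicht}, $X$ has a nonempty invariant open subset of the form $X'\times\A^1$. Remove it and use Noetherian induction.

(b) A $\Gm$-torsor is the complement of the zero section in a line bundle, and a line bundle is negligible. So the torsor has the same $H_c^*$ as its base, up to a shift. This handles tori. A partial flag variety is the union of a point and affine spaces of positive dimension, so its analytification has the cohomology of a point. By (F1) and (F4), so does that of any twisted form. A bundle of flag varieties therefore has the same $H^*_c$ as its base.

(c) This observation is due to Su \cite{Su1,Su2}. We use Voevodsky's motives with compact support $\mathsf M^c$, with integer coefficients \cite{MVW}. For $V$ smooth and connected, $\Hom(\mathsf M(V),\Z[i])$ is $\Z$ if $i=0$ and vanishes otherwise. Resolving $\mathsf M^c(X)$ by the strata of a compactification, and comparing with (F3), gives
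\[
\Hom(\mathsf M^c(X),\Z[i])\cong H^i_c(X^\an).
\]
Applying the same formula to $V\times\mathbb P^1$ shows that $\Hom(\mathsf E(1),\Z[i])=0$ for every effective geometric motive $\mathsf E$. Homotopy invariance and duality give $\mathsf M^c(X)(N)[2N]\cong\mathsf M^c(Z)(b)[2b]$. By the cancellation theorem, $\mathsf M^c(X)$ is of the form $\mathsf E(1)$.
\end{proof}

\subsection{Monomial Valuations}

A \textbf{coordinate system} on an irreducible variety $X$ is a list $y=(y_1,\dots,y_d)$ of algebraically independent generators of $\C(X)$. Put $\omega_y=\bigwedge_i dy_i/y_i$. An absolute value on $\C(X)$ is \textbf{monomial} in $y$ if the value of each Laurent polynomial in $y$ is the largest of the values of its terms. The monomial absolute values form a subset $\Sk(y)\subset X^\an$, which the functions $\log|y_i|$ identify with $\R^d$. The next lemma is an elementary case of the theory of essential skeleta \cite{MN}.

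\begin{lemma}\label{l:skeleton}
\begin{enumerate}
\item[(a)] If $\omega_{y'}$ is a constant multiple of $\omega_y$, then $\Sk(y')=\Sk(y)$.
\item[(b)] If $X$ is smooth and $\omega_y$ is regular on $X$, then $\Sk(y)$ is closed in $X^\an$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\partial_i=y_i\,\partial/\partial y_i$. An absolute value is monomial in $y$ if and only if
\begin{equation}\label{e:derivation}
|\partial_if|\leq|f|\quad\text{for all $i$ and all $f\in\C(X)$.}
\end{equation}
Necessity is clear for Laurent polynomials and passes to quotients. For sufficiency, each term of a Laurent polynomial $f$ is obtained from $f$ by applying a polynomial in the $\partial_i$ with complex coefficients.

(a) At a point of $\Sk(y)$, the matrix $(\partial_iy'_j/y'_j)$ has entries of value at most $1$ and determinant of value $1$. So its inverse also has entries of value at most $1$, and \eqref{e:derivation} holds for $y'$. The other inclusion follows by symmetry.

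(b) Let $\xi$ be in the closure of $\Sk(y)$. Suppose that $\xi$ lies over a nongeneric point of the scheme $X$. Near that point choose \'etale coordinates $f_1,\dots,f_d$ with $f_1$ vanishing at the point, and write $\omega_y=h\,df_1\wedge\dots\wedge df_d$ with $h$ regular. Then $h\det(\partial_if_j)=1$, so \eqref{e:derivation} gives $|hf_1\cdots f_d|\geq1$ on $\Sk(y)$. This contradicts $|f_1(\xi)|=0$. Hence $\xi$ is an absolute value on $\C(X)$, and \eqref{e:derivation} passes to the limit.
\end{proof}

Put $a_0=0$. Then $T^\circ$ is the complement in $\C^n$ of the hyperplanes $a_i=a_j$ for $0\leq i<j\leq n$. A spanning tree $\beta$ on $\{0,\dots,n\}$ gives a coordinate system on $T^\circ$, consisting of the differences along its edges. Define
\[
\cB=\bigcup_\beta\Sk(\beta)\subset(T^\circ)^\an .
\]
This set is $W$-invariant. It is a cone under the scaling $b\mapsto b^t$, $t\geq0$, and its vertex $o$ is the trivial absolute value.

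\begin{lemma}\label{l:bergman}
Let $x$ be the standard coordinates on $\Gm^r$. Then $\bigcup_\beta\Sk(\beta,x)\cong\cB\times\R^r$ is closed in $(T^\circ\times\Gm^r)^\an$, and its complement is negligible.
\end{lemma}

\begin{proof}
The set is closed by Lemma~\ref{l:skeleton}(b). Adjoin the coordinates $a_1,\dots,a_n,x_1,\dots,x_r$ one at a time. Each step replaces a variety $X$ by the complement $X'$ of finitely many disjoint sections in $X\times\A^1$. Let $S\subset X^\an$ and $S'\subset X'^{\,\an}$ be the corresponding sets.

We claim that $S'$ lies over $S$, and that its fibers are the trees spanned by the sections and $\infty$, with their ends removed. For a coordinate $x_i$ this is immediate. For $a_n$, it suffices to show that every point of $\cB$ is monomial for a tree in which $n$ is a leaf. Given a tree, choose the edge $\{j,n\}$ at $n$ for which $|a_n-a_j|$ is least, and replace every other edge $\{l,n\}$ by $\{l,j\}$. This subtracts from one coordinate another of no larger value, which preserves monomiality. The same argument applies to each $a_i$.

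By (F2), the part of $X'^{\,\an}\setminus S'$ over $S$ has negligible fibers. By induction $X^\an\setminus S$ is negligible. The part over it is obtained from an $\A^1$-bundle by removing finitely many copies of the base, so it is negligible too.
\end{proof}

\subsection{Flags and Handleslides}

Let $E$ be the standard complete flag in $\C^n$. Two flags have \textbf{position} $\pos(F,F')=v\in W$ if $(F,F')=\gamma(E,vE)$ for some $\gamma\in\GL_n$. Every flag in position $v$ from $E$ is $yvE$ for a unique $y$ in $U_v=U\cap vU^-v^{-1}\cong\A^{\ell(v)}$, where $U^-$ is the lower unitriangular group. We write $\gr F$ for the ordered list of the $n$ successive quotients of $F$.

A \textbf{handleslide} is a matrix $h_{kl}(z)=I+ze_{kl}$ with $k<l$. A \textbf{gallery} along a word $s_{i_1}\cdots s_{i_L}$ in the simple transpositions is a sequence of flags $G_0,\dots,G_L$ with $\pos(G_{j-1},G_j)=s_{i_j}$. We think of the word as the front diagram of a positive braid. The sequence $p_j=\pos(E,G_j)$ then plays the role of a normal ruling, and we borrow the names for its steps from that setting. The following lemma moves a collection of handleslides $u$ past one crossing.

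\begin{lemma}\label{l:sweep}
Let $G=upE$ with $u\in U$ and $p\in W$. Let $s=s_i$, and let $k<l$ be the numbers $p(i),p(i+1)$ in increasing order. The flags $G'$ with $\pos(G,G')=s$ are listed without repetition as follows.
\begin{enumerate}
\item If $ps>p$, they are the \textbf{departures} $u\,h_{kl}(z)\,psE$ with $z\in\C$.
\item If $ps<p$, they are the \textbf{switches} $u\,h_{kl}(z)\,pE$ with $z\in\C^*$, and the single \textbf{return} $u\,psE$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (1) the flags are $up\,h_{i,i+1}(z)sE$, and $p\,h_{i,i+1}(z)=h_{kl}(z)\,p$. In case (2), apply (1) to $u\,psE$. This lists the other points of the projective line of flags that agree with $G$ except in dimension $i$. The value $z=0$ gives $G$ itself.
\end{proof}

So once $G_0=u_0p_0E$ and the sequence $(p_j)$ are fixed, the galleries form a product of one $\A^1$ for each departure and one $\Gm$ for each switch. Each $G_j$ has a \textbf{frame} $\gamma_j=u_jp_j$ that depends algebraically on these coordinates, with $u_j\in U$ and $G_j=\gamma_jE$.

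\section{The Main Result}\label{s:results}

Let $M^\circ\subset M$ be the open set where $A$ has distinct eigenvalues. Let $Y\to M^\circ$ be the $W$-cover given by ordering them. The ordered eigenvalues define a map $a:Y\to T^\circ$. Twisting by matrices that are diagonal in an eigenbasis of $A$ defines an action of $T$ on $Y$, which $W$ normalizes by permuting the factors of $T$. The proof of Theorem~\ref{t:main} needs two definitions and three preliminary lemmas.

\begin{definition}\label{d:cut}
A \textbf{cut tuple} consists of matrices $A,A_2,D_2,\dots,A_g,D_g$, matrices $C_j\in\cC_j$, and flags $F,F'$, subject to two conditions:
\begin{enumerate}
\item $AF=F$ and $\Pi AF'=F'$;
\item the actions of $A$ on $\gr F$ and of $\Pi A$ on $\gr F'$ are given by the same element $a\in T$.
\end{enumerate}
\end{definition}

A point of $Y$ gives a cut tuple. Here $F$ is spanned by the ordered eigenlines of $A$, and $F'=DF$. It also gives the isomorphism $\theta:\gr F\to\gr F'$ induced by $D$. Conversely, if $a\in T^\circ$, then there is a unique $D$ satisfying \eqref{e:relation} and inducing a given $\theta$. Conjugate so that $F=E$. Then $Y=P/\overline B$, where $P$ is the variety of cut tuples with $F=E$ and $a\in T^\circ$, together with $\theta$, and $\overline B=B/\C^*$. The map $P\to Y$ is a principal bundle.

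\begin{definition}\label{d:type}
Apply the factors of $\Pi$ to $AF'$ one at a time, from right to left, arriving at $F'$. If a factor carries $H$ to $H'$, join $H$ to $H'$ by a path of flags as follows.
\begin{enumerate}
\item For a commutator $[X,Z]$, put $H_1=Z^{-1}H$, $H_2=X^{-1}H_1$ and $H_3=ZH_2$. The path is $H,H_3,H_2,H_1,H'$. Note that $Z(H_1,H_2)=(H,H_3)$ and $X(H_2,H_3)=(H_1,H')$.
\item For $C_j$, fix an order on the eigenvalues of $\cC_j$. The eigenspaces then give a partial flag. Let $H_1$ be its refinement induced by $H$. The path is $H,H_1,H'$. Note that $C_j(H_1,H)=(H_1,H')$.
\end{enumerate}
A pair of consecutive flags is a \textbf{side}. Each of the matrices $A_i,D_i$ ($i\geq2$) and $C_j$ carries one side to another. Fix a reduced word for each element of $W$, and use it to refine each side to a gallery. This gives a gallery $G_0=AF',\dots,G_L=F'$. The \textbf{type} of the cut tuple records the positions of the sides and the sequence $p_j=\pos(F,G_j)$.
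\end{definition}

In (2), let $\xi_j\in T$ be the chosen diagonal representative of $\cC_j$, and let $U_j$ be the unipotent radical of the corresponding standard parabolic subgroup. The position $v=\pos(H_1,H)$ is a minimal coset representative for that parabolic, so $U_v\subset U_j$. We call a side \textbf{maximal} if $v=w_0$ in case (1), or if $U_v=U_j$ in case (2). A cut tuple has \textbf{open type} if all its sides are maximal and all $p_j$ equal $w_0$. This is an open condition.

\begin{lemma}\label{l:cells}
The conjugacy classes of cut tuples of open type form a variety $Q\cong T\times\Gm^m$, where $m=d-2n$ and the first projection is $a$. The corresponding open subset of $Y$ is
\[
Y_0\cong T^\circ\times\Gm^m\times T,
\]
and twisting acts on it by translation of the last factor. The complement $Y\setminus Y_0$ is negligible.
\end{lemma}

\begin{proof}
For a type $\sigma$, let $P_\sigma\subset P$ and $Y_\sigma\subset Y$ be the loci of that type. Positions are semicontinuous, so $Y$ has a filtration by closed subsets whose successive differences are the $Y_\sigma$. Since $A$ fixes $E$, we have $p_0=p_L$. Call this permutation $w$.

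\textbf{Coordinates.} For the moment, drop condition (2) of Definition~\ref{d:cut} and the condition $a\in T^\circ$. The remaining data can be chosen freely in the following order.
\begin{itemize}
\item The flag $G_0$ ranges over $\A^{\ell(w)}$. The rest of the gallery is given by Lemma~\ref{l:sweep}.
\item The matrix $A\in B$ must carry $G_L$ to $G_0$. It ranges over $u_0(B\cap wBw^{-1})u_L^{-1}\cong T\times\A^{N-\ell(w)}$.
\item Each $A_i$ or $D_i$ with $i\geq2$ must carry a given side of position $v$ to another. It ranges over a coset of the stabilizer of the side, which is $T\times\A^{N-\ell(v)}$.
\item In the frame of $H_1$, the matrix $C_j$ is an element of $\xi_jU_j$ carrying $H$ to $H'$. It ranges over a coset of $U_j\cap vUv^{-1}\cong\A^{\dim U_j-\ell(v)}$.
\item The isomorphism $\theta$ ranges over $T$.
\end{itemize}
All these cosets have algebraic base points, because a side of position $v$ whose first flag has frame $\gamma$ equals $\gamma y(E,vE)$ for a unique $y\in U_v$. So the data form a variety $\Gm^r\times\A^b$, where
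\begin{equation}\label{e:b}
b=N+\#\{\text{departures}\}+\sum_{A_i,D_i}\bigl(N-\ell(v)\bigr)+\sum_{C_j}\bigl(\dim U_j-\ell(v)\bigr).
\end{equation}
The eigenvalues of $A$ on $\gr E$ and of $\Pi A$ on $\gr F'$ are invertible functions on this variety. Hence they are constants times monomials on $\Gm^r$. Restoring the two conditions gives $P_\sigma\cong Z_\sigma\times\A^b$, where $Z_\sigma$ is open in a fiber of a homomorphism of tori. In particular, $P_\sigma$ is smooth.

\textbf{Types that are not open.} If $b>N$, then $P_\sigma/U$ is negligible by Lemma~\ref{l:negligible}(c). It is a torsor over $Y_\sigma$ under $T/\C^*$, so $Y_\sigma$ is negligible by Lemma~\ref{l:negligible}(b).

Suppose that $b=N$. By \eqref{e:b}, all sides are maximal and there are no departures. Since $p_0=p_L$, there are no returns either. So every step is a switch, and $ws<w$ for every letter $s$ of the word. By our standing assumption, some maximal side belongs to a commutator or to a noncentral class. Fix one and call it the \emph{long side}. Up to inversion, its position has as inversion set the edges of a complete multipartite graph on $\{1,\dots,n\}$ with at least two parts. This graph is connected, so the word of the long side contains every simple transposition. Hence $w=w_0$, and $\sigma$ is the open type.

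\textbf{The open type.} Use $U$ to arrange that $u_0=I$. There are now no affine coordinates. At a switch with letter $s_i$ and coordinate $z$, the collection $u_j$ gains a handleslide between adjacent indices, and $\gamma_{j-1}^{-1}\gamma_j=I+ze_{i+1,i}$. Write $\nu(\gamma)$ for the monomial matrix in the Bruhat decomposition $\gamma\in U\nu(\gamma)U$. We have
\[
\nu\begin{pmatrix}1&0\\ z&1\end{pmatrix}=\begin{pmatrix}0&-1\\1&0\end{pmatrix}\begin{pmatrix}z&0\\0&z^{-1}\end{pmatrix},
\]
and $\nu$ is multiplicative along reduced words. So for a side whose flags have frames $\gamma,\gamma'$, the matrix $\nu=\nu(\gamma^{-1}\gamma')$ is a constant times $\prod\alpha^\vee(z_\alpha)^{\pm1}$. Here $\alpha$ runs over the inversions of the position of the side, and the $z_\alpha$ are the switch coordinates on that side.

Suppose that a matrix carries a side with invariant $\nu$ to a side with invariant $\nu'$. Let $t_1,t_2\in T$ be the maps that it induces on the graded pieces of the two flags, written in the frames. Then $t_1\nu=\nu't_2$. For $A_i$ and $D_i$ we take $t_1$ as a free coordinate, and for $C_j$ we have $t_1=\xi_j$. The action of $\Pi A$ on $\gr F'$ is the product of $w_0aw_0$, one factor $(t_1t_2^{-1})^{\pm1}$ for each $A_i$ and $D_i$, and one factor $t_2$ for each $C_j$.

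Since $\det\Pi=1$, condition (2) of Definition~\ref{d:cut} is an equation in $T\cap\SL_n$. The switch coordinates of the long side enter it through a $W$-conjugate of $\prod\alpha^\vee(z_\alpha)^{\pm1}$. These coroots generate the coroot lattice, because the inversion graph is connected. So this product is a split surjection onto $T\cap\SL_n$, and we can solve the equation for $n-1$ monomial coordinates on the long side. The solutions form the product of $T$, with coordinate $a$, and another torus.

It remains to divide by $T/\C^*$. This group fixes $a$ and scales the switch coordinates by simple roots, all of which occur. So it acts freely by translations, and $Q\cong T\times\Gm^m$ for some $m$. Finally, $\theta$ makes $Y_0$ a $T$-torsor over $T^\circ\times\Gm^m$, on which twisting acts by translation. It is the restriction of a torsor over the torus $Q$, so it is trivial. Since $Y_0$ is nonempty and open in $Y$, we have $m=d-2n$.
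\end{proof}

\begin{lemma}\label{l:repeated}
The variety $M\setminus M^\circ$ is negligible.
\end{lemma}

\begin{proof}
Stratify by the multiplicities of the eigenvalues of $A$. By (F4) we may pass to the Galois cover $X$ of a stratum on which the distinct eigenvalues are ordered. Let $V_1,V_2,\dots$ be the generalized eigenspaces of $A$, numbered so that $\dim V_1\geq2$.

Let $z$ commute with $A$ and act as the identity on $V_i$ for $i\geq2$. We claim that if twisting by $z$ fixes a point of $M$, then $z=I$. Suppose that $h$ commutes with $A$, with $A_i$ and $D_i$ for $i\geq2$, and with the $C_j$, and that $hDh^{-1}=Dz$. Let $K=\ker(h-\lambda)$ be a nonzero eigenspace, and put $K'=D^{-1}K=\ker(zh-\lambda)$. Both are $A$-invariant. They have the same dimension and the same intersection with $V_i$ for each $i\geq2$. So they also meet $V_1$ in the same dimension, and $\det(A|_K)=\det(A|_{K'})$. By \eqref{e:relation}, $\det(A|_{K'})=\det(\Pi A|_K)$. Hence $\prod_j\det(C_j|_K)=1$, and genericity forces $K=\C^n$. So $h$ is scalar and $z=I$.

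Let $e$ be the nilpotent part of $A$ on $V_1$, extended by zero. On the open subset of $X$ where $e\neq0$, twisting by $I+te+t^2e^2/2+\cdots$ is an action of $\Ga$. By the claim it has no fixed points, so this subset is negligible.

On the remaining subset $X_0$, the matrix $A$ is scalar on $V_1$. Form the bundle $\widehat X\to X_0$ of all $e'\in\mathrm{End}(V_1)$ of rank one and square zero. Twisting by $I+te'$ acts on $\widehat X$ without fixed points, so $\widehat X$ is negligible. It is a $\Gm$-torsor over the bundle of partial flags $\operatorname{im}e'\subset\ker e'\subset V_1$. Now apply Lemma~\ref{l:negligible}(b) twice.
\end{proof}

Let $x=(x_1,\dots,x_m)$ and $\theta=(\theta_1,\dots,\theta_n)$ be coordinates on the last two factors of $Y_0$. Over $T^\circ$, the group $W$ acts on cut tuples by reordering the eigenlines that span $F$ and $F'$. Whenever $wY_0$ meets $Y_0$, this defines a birational map $w$ of $Q$.

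\begin{lemma}\label{l:wall}
Let $s=s_i$, and let $\Delta\subset Q$ be the divisor $a_i=a_{i+1}$. Then $s$ defines a morphism to $Q$ near the generic point of $\Delta$, and this morphism is the identity on $\Delta$.
\end{lemma}

\begin{proof}
Fix a general $a\in T$ with $a_i=a_{i+1}$. The matrices of a cut tuple with this $a$ act irreducibly. Indeed, a proper nonzero invariant subspace $K$ would satisfy
\[
\det(\Pi A|_K)/\det(A|_K)=\textstyle\prod_j\det(C_j|_K).
\]
The right side lies in a fixed finite set that does not contain $1$. The left side is the value at $a$ of one of finitely many characters of the torus $\{a_i=a_{i+1}\}$. This is impossible for general $a$.

Take such a tuple of open type, with $F=E$. Write $A=b$ and $\Pi A=\gamma b'\gamma^{-1}$, where $b,b'\in aU$ and $F'=\gamma E$. Then
\[
(\gamma b'^{-1}\gamma^{-1})\,\Pi=b^{-1}.
\]
Regard the left side as a function of $\gamma$, the $A_i,D_i$ and the $C_j$, with values in a coset of $\SL_n$. By the usual computation for surface relations \cite{HLRV1}, the cokernel of its derivative is dual to the space of traceless matrices that commute with all the matrices of the tuple. This space is zero by irreducibility. So the equation can still be solved after any small change of $b,b'\in aU$, and the solution remains of open type. Cyclic matrices are dense in $aU$. Therefore $A$ and $\Pi A$ are both cyclic at a general point of the irreducible divisor $\Delta$.

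Where $A$ is cyclic, the $j$-th space of $F$ is $\ker\prod_{l\leq j}(A-a_l)$, and similarly for $F'$. Exchanging $a_i$ and $a_{i+1}$ in these formulas extends $s$ algebraically over the cyclic locus, and the extension is the identity where $a_i=a_{i+1}$. Since open type is an open condition, the extension takes values in $Q$ near the generic point of $\Delta$.
\end{proof}

We can now assemble the proof. Lemma~\ref{l:repeated} replaces $M$ by $Y/W$, and Lemma~\ref{l:cells} replaces $Y$ by $Y_0$. The difficulty is that $W$ does not preserve $Y_0$. In Lemma~\ref{l:quotient} we show that it does preserve a closed subset $\cB\times\R^m\times\R^n$ of $Y^\an$ that carries all the cohomology. Lemma~\ref{l:wall} then shows that the factor $\R^m$ is unaffected by taking the quotient. What remains is a symmetric power of the plane.

\begin{proof}[Proof of Theorem~\ref{t:main}]
By Lemma~\ref{l:repeated} and (F1), $H^*_c(M^\an)\cong H^*_c(Y^\an/W)$. By Lemma~\ref{l:quotient} below, this is $\Z$ in degree $d$ and zero in all other degrees. By (F3), the finite complex $\D(M)$ has the integral homology of $S^{d-1}$.

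Let $\overline M$ be a smooth projective compactification with simple normal crossing boundary $\partial$. The rational variety $Y_0$ dominates $M$, so $\overline M$ is unirational. It is therefore simply connected, by Serre's theorem \cite{Serre}. Since $M$ is affine of dimension $d\geq 2n\geq4$, the Lefschetz theorem gives $\pi_1(\partial)\cong\pi_1(\overline M)$. The group $\pi_1(\partial)$ surjects onto the fundamental group of the dual complex of $\partial$; see \cite{Payne}. So $\D(M)$ is a simply connected homology sphere. The theorems of Hurewicz and Whitehead show that it is homotopy equivalent to $S^{d-1}$.
\end{proof}

\begin{lemma}\label{l:quotient}
The group $H^i_c(Y^\an/W)$ is $\Z$ if $i=d$ and is zero otherwise.
\end{lemma}

\begin{proof}
The variety $Y$ is smooth. By Lemmas~\ref{l:bergman} and \ref{l:cells}, the connected component $Y_1$ containing $Y_0$ is the only one that is not negligible. So $Y_1$ is $W$-invariant. By (F4) we may discard the other components and assume that $Y=Y_1$.

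\textbf{Step 1: Logarithmic forms.} For a smooth variety $X$ of dimension $d$, let $\Omega(X)$ be the space of $d$-forms on $X$ with logarithmic poles at infinity. By Deligne's theory \cite{Deligne}, $\Omega(X)=F^dH^d(X;\C)$. This space surjects onto the weight $2d$ graded piece of $H^d(X;\C)$, whose dimension is the rank of $\widetilde H^{d-1}(\D(X))$; see \cite{Payne}. So $\dim\Omega(X)\geq\operatorname{rank}H^d_c(X^\an)$.

The variety $Y_0$ is the complement of a hyperplane arrangement in $\C^d$. By Brieskorn's theorem \cite{Brieskorn}, $H^d(Y_0;\C)$ is spanned by the forms $\omega_\beta\wedge\omega_x\wedge\omega_\theta$. It is therefore pure of weight $2d$, and the inequality above is an equality for $Y_0$. Lemma~\ref{l:cells} now gives
\[
\dim\Omega(Y)\geq\operatorname{rank}H^d_c(Y^\an)=\operatorname{rank}H^d_c(Y_0^\an)=\dim\Omega(Y_0).
\]
Restriction is injective, so $\Omega(Y)=\Omega(Y_0)$. In particular, each form $\omega_\beta\wedge\omega_x\wedge\omega_\theta$ is regular on $Y$, and $W$ preserves their span.

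Put $\omega=\omega_a\wedge\omega_x\wedge\omega_\theta$. Then $\Omega(Y)=\mathcal L\,\omega$, where $\mathcal L\subset\C(a)$ is a finite-dimensional $W$-invariant space containing $1$. For $w\in W$, write $w^*\omega=f\omega$. Then $f\mathcal L\subset\mathcal L$, so $f$ is algebraic over $\C$ and hence constant. It follows that $W$ permutes the forms $\omega_\beta\wedge\omega_x\wedge\omega_\theta$ up to constants.

\textbf{Step 2: An invariant skeleton.} Let
\[
S=\bigcup_\beta\Sk(\beta,x,\theta)\cong\cB\times\R^m\times\R^n.
\]
By Step 1 and Lemma~\ref{l:skeleton}, $S$ is closed in $Y^\an$ and is $W$-invariant. Its complement is negligible by Lemmas~\ref{l:bergman} and \ref{l:cells}. So (F4) gives
\begin{equation}\label{e:S}
H^*_c(Y^\an/W)\cong H^*_c(S/W).
\end{equation}
The subfield $\C(a,x)$ consists of the twist-invariant functions, so it is $W$-invariant. Restricting absolute values to it gives an action of $W$ on $S'=\cB\times\R^m$ that covers the permutation action on $\cB$.

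\textbf{Step 3: Stabilizers act trivially on $\R^m$.} We show that if $w\in W$ fixes $b\in\cB$, then it fixes every point of $\{b\}\times\R^m$. We use Newman's theorem: a homeomorphism of finite order of a connected manifold that fixes a nonempty open set pointwise is the identity \cite[Ch.~III, \S9]{Bredon}.

First let $s=s_i$. Let $b_i\in\cB$ be monomial in the coordinates $\delta=a_i-a_{i+1}$ and $a_l$ for $l\neq i$, with $|\delta|=1/2$ and $|a_l|=1$. Then $s$ fixes the ray $\{b_i^t\}$. By Lemma~\ref{l:wall},
\[
s^*x_j/x_j=1+\delta\,f_j/g_j,
\]
where $f_j,g_j$ are polynomials in these coordinates and $x$, and $g_j$ is not divisible by $\delta$. Consider the points $(b_i^t,r)$ with $t\geq0$ and $r$ in the unit ball of $\R^m$. On this set $|f_j|$ is bounded above and $|g_j|$ is bounded away from zero. So $|s^*x_j|=|x_j|$ there for all large $t$. By Newman's theorem, $s$ is the identity on $\{b_i^t:t>0\}\times\R^m$. By continuity it is the identity on $\{o\}\times\R^m$. Since the $s_i$ generate $W$, all of $W$ acts trivially on $\{o\}\times\R^m$.

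Now suppose that $w$ fixes $b\neq o$. Then $w$ acts on the half-space $\{b^t:t\geq0\}\times\R^m$ and fixes its boundary pointwise. Extend it by the identity to the opposite half-space. By Newman's theorem it is the identity.

\textbf{Step 4: Removing $\R^m$.} Let $\lambda=(\log|\theta_1|,\dots,\log|\theta_n|):S\to\R^n$. Twisting scales $w^*\theta_j$ by the same character as the corresponding permuted coordinate, so their ratio lies in $\C(a,x)$. Hence $\lambda(wy)-w\lambda(y)$ depends only on the image of $y$ in $S'$. Replace $\lambda$ by the average of the functions $w^{-1}\lambda(wy)$ over $W$. We obtain an equivariant homeomorphism $S\cong S'\times\R^n$, where $W$ permutes the coordinates of $\R^n$.

The projection $\pi:S\to\cB\times\R^n$ is an equivariant trivial $\R^m$-bundle. By Step 3, the induced map $\overline\pi:S/W\to(\cB\times\R^n)/W$ also has fibers $\R^m$. Let $q$ be the quotient map of $\cB\times\R^n$. Comparing stalks gives
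\[
R^m\overline\pi_!\Z\cong(q_*R^m\pi_!\Z)^W,
\]
and the other direct images vanish. The sheaf $R^m\pi_!\Z$ is constant on the connected space $\cB\times\R^n$, so $W$ acts on it through a sign character. This character is trivial, because $W$ fixes the fiber over $(o,0)$ pointwise. So $R^m\overline\pi_!\Z$ is the constant sheaf $\Z$, and
\begin{equation}\label{e:shift}
H^i_c(S/W)\cong H_c^{i-m}\bigl((\cB\times\R^n)/W\bigr).
\end{equation}

\textbf{Step 5: The symmetric power.} Let $W$ act diagonally on $T\times T$. By Lemma~\ref{l:bergman} and (F4), the space $(\cB\times\R^n)/W$ has the same $H^*_c$ as $((T^\circ\times T)/W)^\an$.

The complement of $(T^\circ\times T)/W$ in $(T\times T)/W$ is negligible. To see this, stratify it by the multiplicities $\mu_1,\mu_2,\dots$ of the entries of the first factor. Each stratum is a finite quotient of the product of a configuration space with $\prod_i\Sym^{\mu_i}\Gm$. Some $\mu_i$ is at least $2$, and $\Sym^\mu\Gm\cong\Gm\times\A^{\mu-1}$.

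Finally, the monomial absolute values form a closed invariant subset $\R^n\times\R^n$ of $(T\times T)^\an$. Its complement is negligible by the proof of Lemma~\ref{l:bergman}. Its quotient by $W$ is $\Sym^n(\R^2)\cong\C^n$. So $H^*_c((\cB\times\R^n)/W)$ is $\Z$ in degree $2n$ and zero otherwise. Since $m+2n=d$, equations \eqref{e:S} and \eqref{e:shift} complete the proof.
\end{proof}

A single central class $\{\zeta^{-1}I\}$ is generic exactly when $\zeta$ is a primitive $n$-th root of unity. In that case Theorem~\ref{t:main} applies to the character varieties that correspond to Higgs bundles of coprime rank and degree on a compact Riemann surface.

\begin{corollary}\label{c:closed}
Let $g,n\geq1$, and let $\zeta$ be a primitive $n$-th root of unity. The dual boundary complex of
\[
\bigl\{(A_i,D_i)\in\GL_n(\C)^{2g}:[A_1,D_1]\cdots[A_g,D_g]=\zeta I\bigr\}/\PGL_n
\]
is homotopy equivalent to a sphere of dimension $(2g-2)n^2+1$.
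\end{corollary}

\begin{proof}
Take $k=1$ and $\cC_1=\{\zeta^{-1}I\}$, so that $d=(2g-2)n^2+2$.
\end{proof}

\begin{remark}
Theorem~\ref{t:main} and \cite{Su1} together cover all generic character varieties except those of genus zero in which every class has a repeated eigenvalue. Our argument does not reach that case. It needs a curve whose monodromy generically has distinct eigenvalues, and on a punctured sphere there may be no such curve.
\end{remark}

\end{document}
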